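\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Construction}[Thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Matrix models for $q$-Gaussian systems]{Strong convergence of Kikuchi matrices and matrix models for all $q$-Gaussian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

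\begin{abstract}
We prove that tuples of independent directed Kikuchi matrices converge strongly to a $q$-Gaussian system, in the double limit conjectured by Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang. A signed variant covers negative $q$. It follows that for every $-1<q<1$, $q$-Gaussian systems have strongly convergent random matrix models and generate MF algebras. Such models were previously known for $q$ of modulus less than $\sqrt2-1$. The proof splits each matrix into creation and annihilation parts, which satisfy the $q$-commutation relations up to an error that is small in norm. We then show that every bounded solution of these relations obeys a Haagerup-type inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(G_1,\dots,G_k)$ be independent $N\times N$ GUE matrices, and let $s=(s_1,\dots,s_k)$ be a free semicircular system with trace $\tau$. Three classical facts about these objects form the background for this article. Here and below, $f$ is a non-commutative polynomial and $\tr$ is the normalized trace.
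\begin{itemize}
\item \textbf{Fock space model}: $s_i=A_i+A_i^*$, where the creation operators on the full Fock space satisfy $A_i^*A_j=\delta_{ij}$.
\item \textbf{Convergence in distribution} \cite{Voi}: $\tr f(G)\to\tau(f(s))$.
\item \textbf{Strong convergence} \cite{HT}: in addition, $\norm{f(G)}\to\norm{f(s)}$.
\end{itemize}
The last fact implies that $C^*(s_1,\dots,s_k)$ is MF in the sense of \cite{BK}, that is, it embeds in an algebra of the form $\prod_m M_{D_m}(\C)/\bigoplus_m M_{D_m}(\C)$.

Now let $-1<q<1$, and deform the relations to
\begin{equation}\label{Eq:qCCR}
a_i^*a_j=\delta_{ij}+q\,a_ja_i^*,\qquad 1\le i,j\le k .
\end{equation}
Bo\.zejko and Speicher \cite{BS91} constructed a solution $A_1,\dots,A_k$ on the $q$-Fock space. The operators $s_i=A_i+A_i^*$ are called a \emph{$q$-Gaussian system}. Matrix models which converge to it in distribution have long been known for all $q$ \cite{Spe,Sni}. Strong convergence has been harder to obtain. Free monotone transport \cite{GS}, together with \cite{HT}, gives models when $q$ is small in terms of $k$. The recent preprint \cite{Pre} gives models for all $k$, up to the threshold $\sqrt2-1$. The case of larger $q$ is recorded as open in \cite{BKNPW}.

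The article \cite{BKNPW} also proposes a candidate, which comes from spectral algorithms for tensor PCA. The \emph{directed Kikuchi matrix} with parameters $r\le\ell\le n-r$ is indexed by the $\ell$-element subsets of $[n]=\{1,\dots,n\}$. Its entries are
\begin{equation}\label{Eq:Kikuchi}
X[U,U']=\binom{\ell}{r}^{-1/2}\binom{n-\ell}{r}^{-1/2}g_{U\setminus U',\,U'\setminus U}
\quad\text{if } \abs{U\setminus U'}=r,
\end{equation}
and zero otherwise. The $g_{S,T}$, for disjoint $r$-sets $S$ and $T$, are standard complex Gaussians, independent apart from the relation $g_{T,S}=\overline{g_{S,T}}$. Take $k$ independent copies, let $n\to\infty$, and then let $\ell\to\infty$ with $r^2/\ell\to\alpha>0$. It is proved in \cite{BKNPW} that the copies converge in distribution to a $q$-Gaussian system with $q=e^{-\alpha}$, and that the convergence is strong when $k=1$. The authors conjecture that it is strong for all $k$ and $\alpha$.

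In this article we prove that conjecture. For every $f$ and $\epsilon>0$, we show in Theorem~\ref{Thm:Main} that
\[
\lim_{n\to\infty}\mathbb{P}\Bigl(\bigl|\,\norm{f(X_1,\dots,X_k)}-\norm{f(s)}\,\bigr|>\epsilon\Bigr)=0
\quad\text{for all sufficiently large }\ell .
\]
The same theorem treats a signed model, whose limit has $q=-e^{-\alpha}$. Consequently the $q$-Gaussian $C^*$-algebras are MF for all $-1<q<1$.

The proof has three steps. First, we realize the Gaussian entries on a symmetric Fock space, which splits each matrix into a creation part and an annihilation part. For GUE matrices, such parts satisfy the free relations up to $1/N$ times a second quantization operator; see \cite[Section V]{AB}. We need a version of this for a matrix acting on overlapping sets of tensor factors. In the limit $n\to\infty$ it produces isometries indexed by subsets of $[\ell]$, which commute when the subsets are disjoint and otherwise have orthogonal ranges. Relations of this type also underlie the strong convergence theorems of \cite{MT,CGV}.

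Second, we show that normalized sums of these isometries satisfy \eqref{Eq:qCCR} up to an error whose norm tends to zero as $\ell\to\infty$. The direct estimate, from the spectrum of the Kneser graph, only shows that the error is bounded. We improve it by a counting argument.

Third, we show that \emph{every} bounded solution of \eqref{Eq:qCCR} satisfies
\[
\norm{f(a_1+a_1^*,\dots,a_k+a_k^*)}\le\norm{f(s)} .
\]
For $\abs q<\sqrt2-1$ this follows from the description of the universal $C^*$-algebra of the relations by J\o rgensen, Schmitt and Werner \cite{JSW}. For general $q$, we extend Bo\.zejko's Haagerup-type inequality \cite{Boz} from the Fock representation to all representations, and apply it to high powers. Passing from such an inequality to norms by taking powers is a familiar device; see \cite{Bra}, and \cite{Miy} for $q$-Gaussians.

Section~\ref{Sec:Prelim} collects background on the two Fock spaces and defines the matrix models. The three steps are then carried out in reverse order. Section~\ref{Sec:Relations} treats arbitrary solutions of \eqref{Eq:qCCR}. Section~\ref{Sec:Kneser} treats sums of isometries indexed by subsets, and includes a strong central limit theorem for them. Section~\ref{Sec:Strong} takes the limit $n\to\infty$ and proves the main theorem.

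\section{Preliminaries}\label{Sec:Prelim}

Inner products are linear in the second argument. For a tuple $a=(a_1,\dots,a_k)$, we write $a+a^*$ for the tuple $(a_i+a_i^*)_{i=1}^k$.

\subsection{The $q$-Fock space}\label{Subsec:qFock}

Fix $k\ge1$ and $-1<q<1$. Let $H_m$ be the vector space with basis $\{e_w\}$ indexed by the words $w$ of length $m$ in the alphabet $[k]$, equipped with the form
\[
\ip{e_u}{e_w}=\sum_{\pi\in S(m)}q^{\operatorname{inv}(\pi)}\prod_{b=1}^m\delta_{u_b,w_{\pi(b)}} .
\]
This form is positive definite \cite{BS91}. The $q$-Fock space is $\bigoplus_{m\ge0}H_m$, and its vacuum $\Omega$ corresponds to the empty word. The creation operators $A_ie_w=e_{iw}$ are bounded and satisfy \eqref{Eq:qCCR}. We put $s=A+A^*$ and $\tau=\ip{\Omega}{\cdot\,\Omega}$.

\begin{Notation}
For a tuple of operators $a$, define $a(\xi)$, for $\xi\in H_m$, by linear extension of $a(e_w)=a_{w_1}\cdots a_{w_m}$. Let $J$ be the antilinear isometry of $H_m$ which reverses words. For $I\subset[m]$, let $w|I$ be the corresponding subword of $w$, and let
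\[
\iota(I)=\abs{\{(b,c):b<c,\ b\notin I,\ c\in I\}} .
\]
Define linear maps $R_{j,m-j}:H_m\to H_j\otimes H_{m-j}$ and $\xi\mapsto W_a(\xi)$ by
\begin{align*}
R_{j,m-j}\,e_w&=\sum_{\abs I=j}q^{\iota(I)}\,e_{w|I}\otimes e_{w|I^c},\\
W_a(e_w)&=\sum_{I\subset[m]}q^{\iota(I)}\,a(e_{w|I})\,a(Je_{w|I^c})^* .
\end{align*}
\end{Notation}

We will use three known facts.
\begin{itemize}
\item The state $\tau$ is a faithful trace on $C^*(s)$ \cite{BS94}. So for self-adjoint $f$,
\[
\norm{f(s)}=\lim_{m\to\infty}\tau(f(s)^{2m})^{1/2m}.
\]
\item The map $R_{j,m-j}$ is the adjoint of concatenation, and
\begin{equation}\label{Eq:Bozejko}
\norm{R_{j,m-j}}^2\le C_q=\prod_{i\ge1}(1-\abs q^i)^{-1};
\end{equation}
see \cite{Boz}, or \cite{Nou}.
\item If $f$ has degree at most $d$ and $f(s)\Omega=\sum_{m\le d}\xi_m$ with $\xi_m\in H_m$, then by the Wick formula \cite[Proposition 2.7]{BKS},
\begin{equation}\label{Eq:Wick}
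f(A+A^*)=\sum_{m\le d}W_A(\xi_m).
\end{equation}
\end{itemize}

\subsection{Gaussian matrices on the symmetric Fock space}\label{Subsec:Bose}

Let $G_1,\dots,G_k$ be independent GUE matrices indexed by $[n]^r$, with entries of variance $1/N$, where $N=n^r$. Let $\mc F_n$ be the symmetric Fock space with vacuum $\Omega_0$ and annihilation operators $c_{i,ht}$, for $i\in[k]$ and $h,t\in[n]^r$. We only use vectors with finitely many particles. The operators
\begin{equation}\label{Eq:Entries}
N^{-1/2}(c_{i,ht}^*+c_{i,th})
\end{equation}
commute, and their joint moments in the state $\Omega_0$ are those of the entries $(G_i)_{ht}$; see \cite{Jan}.

\begin{Lemma}\label{Lemma:Number}
Let $e,e'$ range over the indices $(i,h,t)$, and let $M_e$ and $K_{e'e}$ be operators on a finite-dimensional Hilbert space $\mc D$. If $\psi\in\mc F_n\otimes\mc D$ has at most $p$ particles, then
\begin{align*}
\Bigl\Vert\sum_e(c_e^*\otimes M_e)\psi\Bigr\Vert^2&\le(p+1)\Bigl\Vert\sum_eM_e^*M_e\Bigr\Vert\norm\psi^2,\\
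\Bigl\Vert\sum_{e,e'}(c_{e'}^*c_e\otimes K_{e'e})\psi\Bigr\Vert&\le p\norm{K}\norm\psi ,
\end{align*}
where $K$ is the block matrix $(K_{e'e})$.
\end{Lemma}

\begin{proof}
The column operator $C:\psi\mapsto(c_e\psi)_e$ has norm at most $\sqrt p$ on vectors with at most $p$ particles, since $C^*C$ is the number operator. The first vector is $C^*$ applied to $(M_e\psi)_e$, and the second is $C^*KC\psi$.
\end{proof}

\subsection{The matrix models}\label{Subsec:Models}

Let $V$ be the set of injective maps $v:[r]\to[\ell]$. We call two of them disjoint if their images are. The space $(\C^n)^{\otimes\ell}$ has a basis indexed by tuples $\sigma\in[n]^\ell$. For $v\in V$ and $h,t\in[n]^r$, let $E^v_{ht}$ be the matrix unit $E_{ht}$ acting on the tensor factors $v(1),\dots,v(r)$. It kills $\sigma$ unless $\sigma\circ v=t$, in which case it overwrites these $r$ coordinates by $h$.

\begin{Defn}\label{Defn:Tensor}
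Let $\varsigma\in\{1,-1\}$. If $\varsigma=1$, put $\mc S=\C$ and $\Psi_v=1$. If $\varsigma=-1$, assume that $r$ is odd. Choose anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_\ell$ on $\mc S=\C^{2^\ell}$, and put $\Psi_v=(\sqrt{-1})^{r(r-1)/2}\gamma_{v(1)}\cdots\gamma_{v(r)}$. The \emph{tensor model with sign $\varsigma$} is the tuple
\[
T_i=\abs V^{-1/2}\sum_{v\in V}\sum_{h,t}(G_i)_{ht}\,E^v_{ht}\otimes\Psi_v,\qquad i\in[k].
\]
\end{Defn}

In both cases $\Psi_v$ is a self-adjoint unitary, and $\Psi_u\Psi_v=\varsigma\Psi_v\Psi_u$ for disjoint $u,v$.

Kikuchi matrices are obtained from the tensor model by a compression. Let $\Pi$ be the projection onto the span of the tuples with distinct entries. For an $\ell$-set $U$, let $\delta_U$ be the normalized sum of its $\ell!$ orderings. Write $h\cap t=\emptyset$ if the tuples $h$ and $t$ have no common entry, and put $\lambda_n^2=r!\binom{n-\ell}{r}n^{-r}$. For fixed $\ell$ and $r$, we have $\lambda_n\to1$.

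\begin{Lemma}\label{Lemma:Compression}
The matrices
\[
\tilde X_i=\lambda_n^{-1}\abs V^{-1/2}\sum_{v\in V}\ \sum_{h\cap t=\emptyset}(G_i)_{ht}\,\Pi E^v_{ht}\Pi
\]
preserve the span of the $\delta_U$. Their restrictions to it are independent directed Kikuchi matrices.
\end{Lemma}

\begin{proof}
The span consists of the symmetric tensors in the range of $\Pi$, and $\tilde X_i$ commutes with permutations of the tensor factors. The entry $\langle\delta_U,\tilde X_i\delta_{U'}\rangle$ vanishes unless $\abs{U\setminus U'}=r$. In that case it equals $\lambda_n^{-1}\abs V^{-1/2}\sum(G_i)_{ht}$, where $h$ runs over the orderings of $U\setminus U'$ and $t$ over those of $U'\setminus U$. The sum is $r!\,N^{-1/2}$ times a standard complex Gaussian. These Gaussians are independent for different pairs of sets, apart from Hermitian symmetry. Since $\abs V=r!\binom\ell r$, the normalization is that of \eqref{Eq:Kikuchi}.
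\end{proof}

\section{Solutions of the $q$-commutation relations}\label{Sec:Relations}

Until Corollary~\ref{Cor:Stable}, $a=(a_1,\dots,a_k)$ is an arbitrary tuple of bounded operators on a Hilbert space $\mc K$ satisfying \eqref{Eq:qCCR}. No vacuum vector is assumed to exist.

\subsection{Normal ordering}

\begin{Lemma}\label{Lemma:Transfer}
Every $*$-polynomial identity satisfied by $A$ is satisfied by $a$.
\end{Lemma}

\begin{proof}
Using \eqref{Eq:qCCR}, any $*$-polynomial can be rewritten as $\sum_{u,w}z_{uw}\,a(e_u)a(e_w)^*$, with coefficients that do not depend on the solution. Suppose that this expression vanishes at $A$ but some $z_{uw}\ne0$. Take such a coefficient with $m=\abs w$ minimal. Applying the operator to $\xi\in H_m$ gives
\[
\sum_u\sum_{\abs w=m}z_{uw}\ip{e_w}{\xi}e_u=0
\]
for all $\xi$. This is impossible, because the form on $H_m$ is non-degenerate.
\end{proof}

\begin{Lemma}\label{Lemma:Ordering}
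For words $u,w$ of length $m$,
\[
a(e_u)^*a(e_w)=\sum_{j=0}^mq^{j^2}\sum_{\abs I=\abs{I'}=m-j}q^{\iota(I')+\iota(I)}\ip{e_{u|I'}}{e_{w|I}}\,a(e_{w|I^c})\,a(e_{u|I'^c})^* .
\]
\end{Lemma}

\begin{proof}
Move $a_{u_1}^*,a_{u_2}^*,\dots$ to the right, one after another, using \eqref{Eq:qCCR}. Each of them either is contracted with one of the remaining factors $a_{w_c}$, or passes all of these factors. Each pass contributes a factor $q$. So the terms are indexed by bijections between subsets $I',I\subset[m]$ of contracted positions in $u$ and $w$. Let $j=m-\abs I$.

An operator $a_{u_b}^*$ with $b\notin I'$ passes the $j$ factors that are never contracted, and also those contracted at a later step. These passes number $j^2+\iota(I')$ in total. An operator $a_{u_b}^*$ with $b\in I'$ passes those factors to the left of its partner that are never contracted, or are contracted later. These passes number $\iota(I)$ plus the number of inversions of the bijection. Summing over the bijections gives the inner product.
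\end{proof}

\subsection{A Haagerup-type inequality}

Define $B_m:H_m\otimes\mc K\to\mc K$ by $B_m(\xi\otimes x)=a(\xi)x$, and put $\beta_m=\norm{B_m}$. Each $\beta_m$ is finite, since $H_m$ is finite-dimensional. For any orthonormal basis $(\eta_\nu)$ of $H_m$,
\begin{equation}\label{Eq:Column}
\sum_\nu\norm{a(\eta_\nu)^*x}^2=\norm{B_m^*x}^2\le\beta_m^2\norm x^2 .
\end{equation}

\begin{Prop}\label{Prop:Uniform}
The number $\beta=\sup_m\beta_m$ is finite.
\end{Prop}

\begin{proof}
Let $\Xi\in H_m\otimes\mc K$ be a unit vector. For each $j$, write
\[
(R_{m-j,j}\otimes1)\Xi=\sum_{\mu,\nu}\zeta_\mu\otimes\eta_\nu\otimes x^{(j)}_{\mu\nu},
\]
where $(\zeta_\mu)$ and $(\eta_\nu)$ are orthonormal bases of $H_{m-j}$ and $H_j$. By \eqref{Eq:Bozejko}, we have $\sum_{\mu,\nu}\Vert x^{(j)}_{\mu\nu}\Vert^2\le C_q$. Lemma~\ref{Lemma:Ordering} gives
\[
\norm{B_m\Xi}^2=\sum_{j=0}^mq^{j^2}\sum_{\mu,\nu,\nu'}\ip{a(\eta_{\nu'})^*x^{(j)}_{\mu\nu}}{a(\eta_\nu)^*x^{(j)}_{\mu\nu'}} .
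\]
By the Cauchy--Schwarz inequality and \eqref{Eq:Column}, the inner sum has modulus at most $C_q\beta_j^2$. Therefore
\[
\beta_m^2\le C_q\sum_{j=0}^m\abs q^{j^2}\beta_j^2 .
\]
Choose $j_0$ with $C_q\sum_{j\ge j_0}\abs q^{j^2}\le\frac12$, and put $b_m=\max_{j\le m}\beta_j^2$. Then
\[
b_m\le C_q\sum_{j<j_0}\beta_j^2+\tfrac12b_m .
\]
As $b_m$ is finite, this bounds it independently of $m$.
\end{proof}

\begin{Thm}\label{Thm:Norm}
For every polynomial $f$, we have $\norm{f(a+a^*)}\le\norm{f(s)}$.
\end{Thm}

\begin{proof}
Let $\xi\in H_m$, and write $R_{j,m-j}\xi=\sum z_{\nu\mu}\,\eta_\nu\otimes\zeta_\mu$ in orthonormal bases. The part of $W_a(\xi)$ with $\abs I=j$ is
\[
\sum_{\nu,\mu}z_{\nu\mu}\,a(\eta_\nu)\,a(J\zeta_\mu)^* .
\]
This is the product of a row of norm $\beta_j$, the scalar matrix $(z_{\nu\mu})$, and a column of norm $\beta_{m-j}$. By \eqref{Eq:Bozejko}, the matrix has Hilbert--Schmidt norm at most $C_q^{1/2}\norm\xi$. Hence
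\[
\norm{W_a(\xi)}\le(m+1)\beta^2C_q^{1/2}\norm\xi .
\]
By Lemma~\ref{Lemma:Transfer}, equation \eqref{Eq:Wick} holds with $a$ in place of $A$. So for $f$ of degree at most $d$,
\[
\norm{f(a+a^*)}\le\beta^2C_q^{1/2}(d+1)^{3/2}\norm{f(s)\Omega}\le\beta^2C_q^{1/2}(d+1)^{3/2}\norm{f(s)} .
\]
Apply this to $(f^*f)^m$, which has degree at most $2md$. Take the $2m$-th root and let $m\to\infty$.
\end{proof}

\begin{Cor}\label{Cor:Stable}
For every $f$ and $\epsilon>0$ there is a $\delta>0$ with the following property. Suppose that $a_1,\dots,a_k$ are bounded operators with $\Vert a_i^*a_j-\delta_{ij}-qa_ja_i^*\Vert\le\delta$ for all $i,j$. Then
\begin{enumerate}
\item[(a)] $\norm{f(a+a^*)}\le\norm{f(s)}+\epsilon$;
\item[(b)] $\abs{\ip\psi{f(a+a^*)\psi}-\tau(f(s))}\le\epsilon$ for every unit vector $\psi$ killed by all $a_i^*$.
\end{enumerate}
\end{Cor}

\begin{proof}
The hypothesis gives the uniform bound $\norm{a_i}^2\le(1+\delta)/(1-\abs q)$. If (a) failed for a sequence of tuples with $\delta\to0$, their image in $\prod_mB(\mc K_m)/\bigoplus_mB(\mc K_m)$ would be an exact solution contradicting Theorem~\ref{Thm:Norm}.

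For (b), put $f(a+a^*)$ in normal order, which introduces an error $O(\delta)$. Only the constant term contributes to the expectation in $\psi$. Evaluating at $A$ and $\Omega$ shows that this term is $\tau(f(s))$.
\end{proof}

\section{Isometries indexed by subsets}\label{Sec:Kneser}

From now on, $r=r(\ell)$ satisfies $r^2/\ell\to\alpha\in(0,\infty)$, and $\ell$ is large. Implied constants depend only on the sequence $r(\ell)$. In this section, $V$ may be any finite set with a map onto the $r$-subsets of $[\ell]$ whose fibers have equal size. The subset attached to $v$ is the \emph{support} of $v$, and also of each $w=(i,v)\in[k]\times V$. The words ``disjoint'' and ``meet'' refer to supports.

\begin{Defn}
A \emph{Kneser family} with sign $\varsigma$ is a family of isometries $L_w$, $w\in[k]\times V$, on a Hilbert space $\mc K$, such that for $w\ne w'$,
\begin{equation}\label{Eq:Kneser}
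L_w^*L_{w'}=\begin{cases}\varsigma L_{w'}L_w^*,&\text{if $w$ and $w'$ are disjoint},\\0,&\text{otherwise}.\end{cases}
\end{equation}
Its \emph{averages} are the operators $a_i=\abs V^{-1/2}\sum_vL_{i,v}$.
\end{Defn}

\subsection{Counting projections}

Fix a Kneser family. For disjoint $w,w'$, equation \eqref{Eq:Kneser} gives $(L_wL_{w'})^*L_{w'}L_w=\varsigma$. Since both products are isometries, $L_wL_{w'}=\varsigma L_{w'}L_w$. It follows that the range projections $P_w=L_wL_w^*$ commute with each other. Two distinct ones are orthogonal if their supports meet. Put
\[
Z=\sum_wP_w,\qquad Z_v=\sum_{w\text{ meets }v}P_w,\qquad\omega=\ell/r .
\]

\begin{Lemma}\label{Lemma:Counting}
\
\begin{enumerate}
\item[(a)] $Z\le\omega$.
\item[(b)] $ZL_{i,v}=L_{i,v}(1+Z-Z_v)$.
\item[(c)] $\sum_{i,v}L_{i,v}Z_vL_{i,v}^*\le\omega$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For each $x\in[\ell]$, the projections $P_w$ whose support contains $x$ are orthogonal, so their sum is at most $1$. Summing over $x$ gives $rZ\le\ell$, which is (a).

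For (b), let $w=(i,v)$. The product $P_{w'}L_w$ equals $L_w$ if $w'=w$, equals $L_wP_{w'}$ if $w'$ is disjoint from $w$, and vanishes otherwise.

The sum in (c) is the sum of the range projections of the isometries $L_wL_{w'}$, over all pairs in which $w'$ meets $w$. As in (a), it suffices to show that these ranges are orthogonal when the support of $w'$ contains a fixed point $x$. So let $(y,y')\ne(w,w')$ be two such pairs. We must show that
\[
D=L_{y'}^*L_y^*L_wL_{w'}
\]
vanishes. If $y=w$, then $y'\ne w'$ and both contain $x$, so $D=0$. If $y\ne w$ and they meet, then again $D=0$.

Suppose that $y$ and $w$ are disjoint, so that $D=\varsigma(L_{y'}^*L_w)(L_y^*L_{w'})$. Since $y'$ meets $y$, we have $y'\ne w$, and likewise $w'\ne y$. Thus $D=0$ unless $y'$ is disjoint from $w$ and $w'$ is disjoint from $y$. In that case $D=\varsigma L_wL_{y'}^*L_{w'}L_y^*$. Now $y'\ne w'$, because $y'$ meets $y$ and $w'$ does not. Both contain $x$, so $D=0$.
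\end{proof}

Let $t=\lceil\ell^{1/5}\rceil$ and $M=\lceil\ell^{1/4}\rceil$. Define the spectral projections
\[
Q_v=\one[\,Z>M\text{ and }Z_v<t\,]
\]
and the numbers
\[
\kappa=M+1+\omega/t,\qquad\eta=M^te^{-(M-t)r^2/\ell} .
\]
Since $\omega\asymp\ell^{1/2}$, we have $\kappa=O(\ell^{3/10})$, while $\eta$ decays faster than any power of $\ell$.

\begin{Lemma}\label{Lemma:Split}
For each $i$,
\[
\sum_vL_{i,v}(1-Q_v)L_{i,v}^*\le\kappa,\qquad\frac1{\abs V}\sum_vQ_v\le\eta .
\]
\end{Lemma}

\begin{proof}
We have $1-Q_v\le\one[Z\le M]+Z_v/t$. By Lemma~\ref{Lemma:Counting}(c), the second term contributes at most $\omega/t$. By Lemma~\ref{Lemma:Counting}(b),
\[
L_{i,v}\,\one[Z\le M]\,L_{i,v}^*\le L_{i,v}\,\one[1+Z-Z_v\le M+1]\,L_{i,v}^*=\one[Z\le M+1]\,P_{i,v}.
\]
The sum of these over $v$ is at most $\one[Z\le M+1]\,Z\le M+1$.

The second inequality can be checked on each character of the commutative algebra generated by the $P_w$. The indices $w$ at which the character equals $1$ are pairwise disjoint. If there are at most $M$ of them, all $Q_v$ vanish. Otherwise, fix $M$ of them. If $Q_v=1$, then $v$ meets fewer than $t$ of these, so it is disjoint from some $M-t$ of them. There are at most $M^t$ such subfamilies. A uniformly random $r$-set misses a given set of size $(M-t)r$ with probability at most $e^{-(M-t)r^2/\ell}$.
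\end{proof}

\subsection{Approximate relations}

\begin{Prop}\label{Prop:Approx}
Let $q=\varsigma e^{-\alpha}$. There are numbers $\delta_\ell\to0$ such that the averages of every Kneser family with sign $\varsigma$ have the following properties.
\begin{enumerate}
\item[(a)] $\Vert a_i^*a_j-\delta_{ij}-qa_ja_i^*\Vert\le\delta_\ell$.
\item[(b)] Let $\Pi$ and $\Pi_{xy}$, for $1\le x<y\le\ell$, be projections with sum $1$. Suppose that $\Pi L_w\Pi_{xy}=0$ whenever $w$ is disjoint from $\{x,y\}$. Then $\norm{\Pi a_i(1-\Pi)}\le\delta_\ell$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\mathbf L_i:\C^V\otimes\mc K\to\mc K$ be the row $(L_{i,v})_v$, and let $\mathbf Q=\bigoplus_vQ_v$. By Lemmas~\ref{Lemma:Counting}(a) and~\ref{Lemma:Split},
\begin{equation}\label{Eq:Rows}
\norm{\mathbf L_i}^2\le\omega,\qquad\norm{\mathbf L_i(1-\mathbf Q)}^2\le\kappa .
\end{equation}

(a) Put $q_\ell=\binom{\ell-r}r/\binom\ell r$, so that $q_\ell\to e^{-\alpha}$. Define a matrix $\Lambda$ by
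\[
\Lambda_{uv}=\abs V^{-1}\bigl(\one[u,v\text{ are disjoint}]-q_\ell\bigr).
\]
Then \eqref{Eq:Kneser} gives
\begin{equation}\label{Eq:Error}
a_i^*a_j-\delta_{ij}-\varsigma q_\ell\,a_ja_i^*=\varsigma\,\mathbf L_j(\Lambda\otimes1)\mathbf L_i^* .
\end{equation}
The Kneser graph on $r$-subsets of $[\ell]$ has eigenvalues $(-1)^m\binom{\ell-r-m}{r-m}$ for $0\le m\le r$, and $m=0$ corresponds to the constants \cite{Lov}. So $\norm\Lambda=q_\ell\,r/(\ell-r)$.

In each character, $\mathbf Q$ selects at most $\eta\abs V$ rows of $\Lambda$, and all entries of $\Lambda$ have modulus at most $1/\abs V$. Bounding the operator norm by the Hilbert--Schmidt norm gives $\norm{\mathbf Q(\Lambda\otimes1)}\le\sqrt\eta$. Now write
\[
\Lambda=(1-\mathbf Q)\Lambda(1-\mathbf Q)+\mathbf Q\Lambda+(1-\mathbf Q)\Lambda\mathbf Q .
\]
By \eqref{Eq:Rows}, the norm of \eqref{Eq:Error} is at most
\[
\kappa\norm\Lambda+2\omega\sqrt\eta=O(\ell^{-1/5}).
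\]
In particular $\norm{a_i}^2\le(1+o(1))/(1-q_\ell)$ is bounded, so we may replace $\varsigma q_\ell$ by $q$.

(b) Define $\phi_{xy}\in\C^V$ by $\phi_{xy}(v)=\abs V^{-1/2}\one[v\text{ meets }\{x,y\}]$, and put
\[
\Phi\psi=\sum_{x<y}\phi_{xy}\otimes\Pi_{xy}\psi .
\]
The hypothesis implies $\Pi a_i(1-\Pi)=\Pi\mathbf L_i\Phi$. The $\Pi_{xy}$ are mutually orthogonal, so $\norm\Phi^2\le2r/\ell$. By Lemma~\ref{Lemma:Split},
\[
\norm{\mathbf Q\Phi\psi}\le\sum_{x<y}\sqrt\eta\,\norm{\Pi_{xy}\psi}\le\ell\sqrt\eta\norm\psi .
\]
Hence \eqref{Eq:Rows} gives $\norm{\mathbf L_i\Phi}\le\sqrt{2\kappa r/\ell}+\ell\sqrt{\omega\eta}=O(\ell^{-1/10})$.
\end{proof}

\begin{Remark}
Using only $\norm{\mathbf L_i}^2\le\omega$, one would bound \eqref{Eq:Error} by $\omega\norm\Lambda$, which tends to $e^{-\alpha}$ and not to zero. Lemma~\ref{Lemma:Split} replaces $\omega$ by $\kappa=o(\omega)$.
\end{Remark}

The creation operators of the trace monoid of the Kneser graph, with $k$ colors, form a Kneser family with sign $1$. The resulting operators $\Sigma_i=a_i+a_i^*$ are the limits in distribution of Kikuchi matrices for fixed $\ell$ and $r$ \cite{BKNPW}.

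\begin{Cor}[Strong central limit theorem]
For $q=e^{-\alpha}$ and every $f$, we have $\norm{f(\Sigma)}\to\norm{f(s)}$ as $\ell\to\infty$.
\end{Cor}

\begin{proof}
The upper bound follows from Proposition~\ref{Prop:Approx}(a) and Corollary~\ref{Cor:Stable}(a). For the lower bound, apply Corollary~\ref{Cor:Stable}(b) to the vacuum vector and the polynomials $(f^*f)^m$, and use the faithfulness of $\tau$.
\end{proof}

\section{Strong convergence}\label{Sec:Strong}

\subsection{The limit $n\to\infty$}

In this subsection $\ell$ and $r$ are fixed, and $V$ is the set of injective maps from Section~\ref{Subsec:Models}. On $\mc F_n\otimes(\C^n)^{\otimes\ell}\otimes\mc S$, define
\[
L^{(n)}_{i,v}=N^{-1/2}\sum_{h,t}c_{i,ht}^*\otimes E^v_{ht}\otimes\Psi_v .
\]
When $\varsigma=1$, define also
\[
\tilde L^{(n)}_{i,v}=N^{-1/2}\sum_{h\cap t=\emptyset}c_{i,ht}^*\otimes\Pi E^v_{ht}\Pi .
\]
Substituting \eqref{Eq:Entries} for the Gaussian entries turns the random matrices $T_i$ and $\tilde X_i$ into the operators
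\[
\abs V^{-1/2}\sum_v\bigl(L^{(n)}_{i,v}+L^{(n)*}_{i,v}\bigr)
\quad\text{and}\quad
\lambda_n^{-1}\abs V^{-1/2}\sum_v\bigl(\tilde L^{(n)}_{i,v}+\tilde L^{(n)*}_{i,v}\bigr).
\]
We call these their \emph{Fock versions}.

\begin{Lemma}\label{Lemma:Finite-n}
On vectors with at most $p$ particles:
\begin{enumerate}
\item[(a)] the operators $L^{(n)}_w$ satisfy $L_w^*L_w=1$ and \eqref{Eq:Kneser}, with errors of norm at most $(p+1)/n$;
\item[(b)] if $\varsigma=1$, then $\Vert L^{(n)}_w\Pi-\tilde L^{(n)}_w\Vert^2\le2r\ell(p+1)/n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By the canonical commutation relations,
\begin{multline*}
L^{(n)*}_{i,u}L^{(n)}_{j,v}=\Bigl(\frac{\delta_{ij}}N\sum_{h,t}1\otimes E^u_{th}E^v_{ht}\\
+\frac1N\sum_{h,t,h',t'}c_{j,h't'}^*c_{i,ht}\otimes E^u_{th}E^v_{h't'}\Bigr)\otimes\Psi_u\Psi_v .
\end{multline*}
We estimate the two sums by Schur's test. In each case the adjoint has the same form with $u$ and $v$ exchanged, so it is enough to bound the column sums.

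If $u=v$, the first term equals $\delta_{ij}$. Suppose that $u(b)\ne v(b)$ for some $b$, and apply the first sum to a basis tuple $\sigma$. This forces $t=\sigma\circ v$. It also forces $h_b$ to equal either $\sigma(u(b))$ or another coordinate of $h$. So at most $n^{r-1}$ choices of $h$ contribute, and the first term has norm at most $1/n$.

If $u$ and $v$ are disjoint, then $E^u_{th}$ and $E^v_{h't'}$ commute, and the second term is exactly $\varsigma L^{(n)}_{j,v}L^{(n)*}_{i,u}$. Otherwise $u(b)=v(b')$ for some $b,b'$. Consider the block matrix with entries $K_{h't',ht}=N^{-1}E^u_{th}E^v_{h't'}$. A column, indexed by $(h,t,\sigma)$, can have a non-zero entry only where $t'=\sigma\circ v$ and $h'_{b'}=h_b$. So $\norm K\le1/n$, and by Lemma~\ref{Lemma:Number} the second term has norm at most $p/n$.

(b) The difference has the form $\sum c_{i,ht}^*\otimes M_{ht}$, where each $N^{1/2}M_{ht}$ is a partial permutation matrix. It is non-zero on $\sigma$ only if $\sigma$ has distinct entries, $t=\sigma\circ v$, and $h$ has a repeated entry or an entry in common with $\sigma$. The proportion of such $h$ is at most $2r\ell/n$. Thus $\sum M_{ht}^*M_{ht}$ is diagonal with entries at most $2r\ell/n$, and Lemma~\ref{Lemma:Number} applies.
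\end{proof}

\begin{Construction}\label{Constr:Limit}
Let $p_n=\lfloor n^{1/3}\rfloor$, and fix a free ultrafilter $\mathfrak u$ on $\mathbb N$. Consider the bounded sequences $(\psi_n)$, with $\psi_n\in\mc F_n\otimes(\C^n)^{\otimes\ell}\otimes\mc S$, such that $\psi_n$ has at most $p_n+C$ particles for some $C$ independent of $n$. Let $\mc K$ be the Hilbert space obtained from them by separation and completion, with the inner product $\lim_{\mathfrak u}\ip{\psi_n}{\psi_n'}$.

The operators $L^{(n)}_w$ and their adjoints preserve this space of sequences. By Lemma~\ref{Lemma:Finite-n}(a), they induce a Kneser family $(L_w)$ with sign $\varsigma$ on $\mc K$, together with its adjoints. Let $a_i$ be its averages. The Fock versions of the $T_i$ induce the operators $x_i=a_i+a_i^*$.

Suppose that $\varsigma=1$. The projection $\Pi$ induces a projection on $\mc K$, which we also denote by $\Pi$. By Lemma~\ref{Lemma:Finite-n}(b), $\tilde L^{(n)}_w$ induces $L_w\Pi$. Since $\Pi\tilde L^{(n)}_w=\tilde L^{(n)}_w$, we get $L_w\Pi=\Pi L_w\Pi$. So the Fock versions of the $\tilde X_i$ induce the operators $\Pi x_i\Pi$.
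\end{Construction}

\begin{Lemma}\label{Lemma:Commute}
If $\varsigma=1$, then $\norm{(1-\Pi)x_i\Pi}\le\delta_\ell$.
\end{Lemma}

\begin{proof}
Since $(1-\Pi)a_i\Pi=0$, the norm in question equals $\norm{\Pi a_i(1-\Pi)}$. Let $\Pi_{xy}$ be induced by the projection onto the span of those tuples $\sigma$ for which $(x,y)$ is the lexicographically first pair with $x<y$ and $\sigma(x)=\sigma(y)$. These projections have sum $1-\Pi$. If $w$ is disjoint from $\{x,y\}$, then $L_w^{(n)}$ does not change the coordinates $x$ and $y$, so $\Pi L_w\Pi_{xy}=0$. Now apply Proposition~\ref{Prop:Approx}(b).
\end{proof}

\subsection{The main theorem}

\begin{Thm}\label{Thm:Main}
Let $k\ge1$ and $\alpha>0$, and let $r=r(\ell)$ satisfy $r^2/\ell\to\alpha$. Let $Y=Y(n,\ell)$ be one of the following:
\begin{enumerate}
\item[(i)] a $k$-tuple of independent directed Kikuchi matrices, in which case put $q=e^{-\alpha}$;
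\item[(ii)] the tensor model with sign $\varsigma$, with $r$ odd if $\varsigma=-1$, in which case put $q=\varsigma e^{-\alpha}$.
\end{enumerate}
Let $s$ be the $q$-Gaussian system with $k$ variables. For every polynomial $f$ and every $\epsilon>0$ there is an $\ell_0$ such that, for each $\ell\ge\ell_0$, the inequalities
\[
\abs{\tr f(Y)-\tau(f(s))}\le\epsilon,\qquad\bigl|\,\norm{f(Y)}-\norm{f(s)}\,\bigr|\le\epsilon
\]
hold with probability tending to $1$ as $n\to\infty$.
\end{Thm}

\begin{proof}
By taking real and imaginary parts for the trace, and $f^*f$ for the norm, we may assume that $f$ is self-adjoint. Let $d\ge1$ be a bound for its degree. In case (i), realize $Y$ as in Lemma~\ref{Lemma:Compression}. Let $\mc D_n$ be the space on which $Y$ acts, so that $\dim\mc D_n\le(2n)^\ell$. Let $\mathsf Y$ be the Fock version of $Y$, acting on $\mc F_n\otimes\mc D_n$. Put $\theta=\epsilon/4$.

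\emph{Estimates on Fock space.}
By Proposition~\ref{Prop:Approx}(a), the $x_i$ are bounded uniformly in $\ell$. So in case (i), Lemma~\ref{Lemma:Commute} and a telescoping sum give
\[
\norm{f(\Pi x\Pi)\Pi-f(x)\Pi}=O_f(\delta_\ell).
\]
Combine this with Proposition~\ref{Prop:Approx}(a) and Corollary~\ref{Cor:Stable}. For all $\ell$ beyond some $\ell_0$, which does not depend on $\mathfrak u$, we obtain in both cases
\[
\lim_{\mathfrak u}\norm{f(\mathsf Y)\psi_n}\le\norm{f(s)}+\theta
\]
for every sequence of unit vectors $\psi_n\in\mc F_n\otimes\mc D_n$ with at most $p_n$ particles. If $\psi_n=\Omega_0\otimes\zeta_n$, then the class of $(\psi_n)$ is killed by all $a_i^*$, and we also obtain
\[
\lim_{\mathfrak u}\abs{\ip{\psi_n}{f(\mathsf Y)\psi_n}-\tau(f(s))}\le\theta .
\]
Fix such an $\ell$. The ultrafilter and the vectors were arbitrary, so for all large $n$,
\begin{gather}
\norm{f(\mathsf Y)\psi}\le(\norm{f(s)}+2\theta)\norm\psi\quad\text{if $\psi$ has at most $p_n$ particles},\label{Eq:Low}\\
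\abs{\mathbb E\tr f(Y)-\tau(f(s))}\le2\theta .\label{Eq:Mean}
\end{gather}

\emph{Upper bound for the norm.}
Let $m=\lfloor p_n/d\rfloor$, and let $\zeta$ run over an orthonormal basis of $\mc D_n$. Each application of $f(\mathsf Y)$ adds at most $d$ particles. So \eqref{Eq:Low} can be applied $m$ times, and
\begin{equation}\label{Eq:Moment}
\mathbb E\norm{f(Y)}^{2m}\le\mathbb E\Tr f(Y)^{2m}=\sum_\zeta\norm{f(\mathsf Y)^m(\Omega_0\otimes\zeta)}^2\le(2n)^\ell(\norm{f(s)}+2\theta)^{2m}.
\end{equation}
Since $m/\log n\to\infty$, Markov's inequality shows that $\norm{f(Y)}\le\norm{f(s)}+\epsilon$ with probability tending to $1$.

\emph{Traces.}
Increase $\ell_0$ so that \eqref{Eq:Moment} also applies to the coordinate polynomials. By Jensen's inequality, every moment of $\norm{Y_i}$ is then bounded as $n\to\infty$. The matrix $Y_i$ is a linear function of $G_i$, and $\norm{Y_i}\le C_\ell\norm{G_i}_{HS}$ for large $n$. The coordinates of $G_i$ in a Hilbert--Schmidt orthonormal basis of the Hermitian matrices are independent Gaussians of variance $1/N$. So the Gaussian Poincar\'e inequality gives
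\[
\operatorname{Var}\bigl(\tr f(Y)\bigr)\le\frac{C_{f,\ell}}N\,\mathbb E\Bigl(1+\max_i\norm{Y_i}\Bigr)^{2d}\longrightarrow0 .
\]
Together with \eqref{Eq:Mean}, this proves the statement about traces.

\emph{Lower bound for the norm.}
We may assume that $\norm{f(s)}>\epsilon$. Since $\tau$ is faithful, there is an $m_0$ with $\tau(f(s)^{2m_0})>(\norm{f(s)}-\epsilon)^{2m_0}$. Apply the statement about traces to $f^{2m_0}$, with a sufficiently small tolerance, and use $\norm{f(Y)}^{2m_0}\ge\tr f(Y)^{2m_0}$.
\end{proof}

\begin{Cor}
Let $-1<q<1$ and $k\ge1$. There is a sequence of $k$-tuples of Hermitian Gaussian random matrices which converges strongly, in probability, to the $q$-Gaussian system with $k$ variables. In particular, $C^*(s_1,\dots,s_k)$ is MF.
\end{Cor}

\begin{proof}
For $q=0$ this is the theorem of \cite{HT}. Otherwise, use the tensor model with $\varsigma=\operatorname{sgn}q$, $\alpha=-\log\abs q$, and $r(\ell)$ an odd integer nearest to $\sqrt{\alpha\ell}$. Enumerate the polynomials with coefficients in $\mathbb Q(\sqrt{-1})$. By Theorem~\ref{Thm:Main}, we can choose $\ell_m$ and then $n_m$ so that, with probability at least $1-2^{-m}$, the traces and norms of the first $m$ polynomials in $Y(n_m,\ell_m)$ are within $1/m$ of their limits. By the Borel--Cantelli lemma, these traces and norms converge almost surely. The matrices are then uniformly bounded, so the convergence extends to all polynomials.

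For any outcome where this holds, the map sending $f(s)$ to the class of the sequence $(f(Y(n_m,\ell_m)))_m$ is an isometric $*$-homomorphism into $\prod_mM_{D_m}(\C)/\bigoplus_mM_{D_m}(\C)$. It extends to $C^*(s_1,\dots,s_k)$.
\end{proof}

\begin{Remark}
Theorem~\ref{Thm:Main} concerns the iterated limit, as does the conjecture in \cite{BKNPW}. We do not identify a limit of the norms for fixed $\ell$ and $r$, and we do not determine how slowly $n$ may grow with $\ell$. The theorem makes no claim about undirected Kikuchi matrices.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AB} M. Anshelevich and D. Buzinski, \emph{Hermite trace polynomials and chaos decompositions for the Hermitian Brownian motion}, arXiv preprint, 2022.

\bibitem{BKNPW} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti, and R. Wang, \emph{Convergence of Kikuchi matrices to $\Gamma$-independent and $q$-Gaussian limits}, arXiv:2610.02008, 2026.

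\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. \textbf{307} (1997), 343--380.

\bibitem{Boz} M. Bo\.zejko, \emph{Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{2} (1999), 203--220.

\bibitem{BKS} M. Bo\.zejko, B. K\"ummerer, and R. Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. \textbf{185} (1997), 129--154.

\bibitem{BS91} M. Bo\.zejko and R. Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math. Phys. \textbf{137} (1991), 519--531.

\bibitem{BS94} M. Bo\.zejko and R. Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. \textbf{300} (1994), 97--120.

\bibitem{Bra} M. Brannan, \emph{Strong asymptotic freeness for free orthogonal quantum groups}, Canad. Math. Bull. \textbf{57} (2014), 708--720.

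\bibitem{CGV} C.-F. Chen, J. Garza-Vargas, and R. van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593, 2024.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014), 613--661.

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: $\operatorname{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{JSW} P. E. T. J\o rgensen, L. M. Schmitt, and R. F. Werner, \emph{$q$-canonical commutation relations and stability of the Cuntz algebra}, Pacific J. Math. \textbf{165} (1994), 131--151.

\bibitem{Lov} L. Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory \textbf{25} (1979), 1--7.

\bibitem{MT} M. Magee and J. Thomas, \emph{Strongly convergent unitary representations of right-angled Artin groups}, arXiv:2308.00863, 2023.

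\bibitem{Miy} A. Miyagawa, \emph{A short note on strong convergence of $q$-Gaussians}, Internat. J. Math. \textbf{34} (2023).

\bibitem{Nou} A. Nou, \emph{Non injectivity of the $q$-deformed von Neumann algebra}, Math. Ann. \textbf{330} (2004), 17--38.

\bibitem{Sni} P. \'Sniady, \emph{Gaussian random matrix models for $q$-deformed Gaussian variables}, Comm. Math. Phys. \textbf{216} (2001), 515--537.

\bibitem{Spe} R. Speicher, \emph{A non-commutative central limit theorem}, Math. Z. \textbf{209} (1992), 55--66.

\bibitem{Pre} \emph{Strongly convergent matrix models for $q$-Gaussian algebras}, preprint, cited here as described in \cite{BKNPW}.

\bibitem{Voi} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\end{thebibliography}

\end{document}
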